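\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{out*}{Outline}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{Torsion groups, homological dimension one, and asymptotic dimension}
\author{Claude}
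\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every prime $p$ we construct an infinite finitely generated residually finite $p$-group that is amenable, has asymptotic dimension one, and has homological dimension one over $\Z[1/p]$. This disproves, over every field, the conjecture of Bridson and Kropholler that groups of homological dimension one are filtered colimits of groups of cohomological dimension at most one. It also shows that an amenable group of finite cohomological dimension over a field need not be elementary amenable, answering a question raised by Degrijse. The starting point is Fournier-Facio's method of iterated Dehn filling inside finite-index subgroups of hyperbolic virtually special groups.
\end{abstract}

\section{Introduction}

Groups of cohomological dimension one are completely understood. Over $\Z$ they are free \cite{stallings, swan}. Over a non-zero commutative ring $k$, we have $\cd_k G \leq 1$ if and only if $G$ acts on a tree with finite stabilisers whose orders are invertible in $k$ \cite{dunwoody}. Much less is known about \emph{homological} dimension. A filtered colimit of groups with $\cd_k \leq 1$ has $\hd_k \leq 1$, and Bridson and Kropholler conjectured that there are no other examples \cite[Conjecture II.1]{BK}. This holds for groups of type $\mathrm{FP}_2$ over $k$, because finitely presented flat modules are projective. It is also known for elementary amenable groups \cite[Proposition II.12]{BK} and, when $k = \Z$, for groups that satisfy the Atiyah conjecture \cite{KLL}. We show that it fails as soon as some prime is invertible in $k$.

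\begin{mainthm}
For every prime $p$ there exists an infinite, $2$-generated, residually finite $p$-group $G$ with the following properties.
\begin{itemize}
\item If $k$ is a non-zero commutative ring in which $p$ is invertible, then $\hd_k G = 1$ and $\cd_k G = 2$, and $G$ is not a filtered colimit of groups with $\cd_k \leq 1$.
\item $G$ is amenable but not elementary amenable, and its asymptotic dimension is $1$.
\end{itemize}
\end{mainthm}

\subsection*{Homological dimension}

The main theorem disproves the conjecture over every field, and over every subring of $\Q$ other than $\Z$. The remaining rings are those in which no prime is invertible, and over these a group of finite homological dimension is torsion-free. Our method says nothing about that case (Remark \ref{rem:integral}).

Bridson and Kropholler also ask whether every group of homological dimension $\ell$ is a filtered colimit of groups of cohomological dimension at most $\ell$ \cite[Question II.13]{BK}. When some prime is invertible in $k$, the answer is negative for every $\ell \geq 1$ (Corollary \ref{higher}).

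\subsection*{Amenability and asymptotic dimension}

The homological dimension of an elementary amenable group is either infinite or equal to its Hirsch length \cite{KM}. Degrijse observed that no other amenable group was known to have finite cohomological dimension over any field. He asked whether amenable groups of finite cohomological dimension over some ring or field must be elementary amenable \cite[Introduction]{degrijse}. Our groups are counterexamples over every field, and by Dunwoody's theorem their dimension is as small as possible.

The situation for asymptotic dimension is similar. Finitely presented groups of asymptotic dimension one are virtually free \cite{FW, gentimis}. The lamplighter group shows that finite presentability is needed, but it still acts on a tree without a fixed point, which a finitely generated torsion group cannot do. To our knowledge, ours are the first infinite finitely generated torsion groups, and the first amenable groups outside the elementary amenable class, that are shown to have finite asymptotic dimension. For comparison, the first Grigorchuk group has infinite asymptotic dimension \cite{smith}.

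\subsection*{Method}

Two familiar sources of exotic groups are unsuitable here.
\begin{itemize}
\item Finitely generated branch groups contain direct products of arbitrarily many infinite finitely generated groups, so they are infinite-dimensional.
\item Iterated small cancellation can be performed with homological control \cite{FFS}. That control comes from asphericity, which makes classes in second homology survive. We need all of them to die.
\end{itemize}

We use an idea that Fournier-Facio introduced to study profinite invariants \cite{FF}. By the Malnormal Special Quotient Theorem, a hyperbolic virtually special group has many Dehn fillings that are again hyperbolic and virtually special, and their kernels may be placed inside any given finite-index subgroup. Iterating produces a sequence $G_1 \to G_2 \to \cdots$ in which a chosen finite quotient $G_i/K_i$ of each term survives in the limit.

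In \cite{FF} these quotients serve to prove residual finiteness. We also use them to store geometric information. Given a scale $r$, we cut $G_i$ into thick slabs along a virtual homomorphism to $\Z$, and colour the slabs alternately black and white. This colouring factors through a finite quotient. Its monochromatic components at scale $r$ may be infinite, but their stabilisers are conjugate into a quasiconvex subgroup of infinite index. Further Dehn fillings make this subgroup finite, and from then on the components are finite. The limit therefore has, at every scale, a periodic two-colouring with finite components. This one property gives asymptotic dimension one, amenability, and homological dimension one over $\Q$.

The Malnormal Special Quotient Theorem does not control which primes appear in the torsion. To obtain $p$-groups, we run the same iteration with an explicit substitute for it, defined on graph products of cyclic $p$-groups.

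Several ingredients have precedents. Finite quotients are carried along a sequence of large groups in \cite{OO}, and finitely generated subgroups are made finite one at a time in \cite{EJ}. Making slabs finite is modelled on the elementary amenable lacunary hyperbolic groups of \cite{OOS}, where the homomorphism to $\Z$ is fixed throughout. Making quasiconvex subgroups finite by induction on height is due to Agol, Groves and Manning \cite{AGM09, agol}; see also \cite[Chapter 12]{wise}. The homomorphism in Section \ref{s:p} is a variant of the Haglund--Wise map to a right-angled Artin group \cite{HW}, and its iteration recalls Osajda's construction of hyperbolic Coxeter groups \cite{osajda}.

\begin{out*}
Section \ref{s:prelim} collects the tools, including the criterion in terms of colourings. Section \ref{s:first} carries out the construction sketched above, which suffices in characteristic zero. Section \ref{s:p} treats $p$-groups and proves the main theorem. Section \ref{s:remarks} contains further consequences and describes what remains open.
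\end{out*}

\section{Preliminaries}
\label{s:prelim}

Throughout, $k$ is a non-zero commutative ring. A finitely generated group comes with a finite symmetric generating set $S$ and the left-invariant word metric $d$, and its quotients carry the image of $S$. Finite groups count as virtually cyclic.

\subsection{Group-theoretic Dehn filling}

A group is \emph{virtually special} if some finite-index subgroup is the fundamental group of a compact special cube complex. In such a complex hyperplanes are embedded and two-sided. Hyperbolic virtually special groups are residually finite, and their quasiconvex subgroups are separable \cite{HW}.

Let $G$ be hyperbolic relative to $\{P_1, \ldots, P_m\}$. Given normal subgroups $N_i \lhd P_i$, the corresponding \emph{filling} $\bar G$ is the quotient of $G$ by the normal closure of $\bigcup N_i$. A statement holds for \emph{sufficiently long} fillings if it holds whenever the $N_i$ avoid a certain finite subset of $G \setminus \{1\}$.

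\begin{theorem}[{\cite[Theorem 1.1]{osin07}}]
\label{filling}
For sufficiently long fillings, the groups $P_i/N_i$ embed in $\bar G$, and $\bar G$ is hyperbolic relative to them. In particular, their pairwise intersections are finite.
\end{theorem}

\begin{proposition}[{\cite[Corollaries 1.7 and 4.5]{osin06}}]
\label{elementary}
If an infinite group is hyperbolic relative to a finite collection of proper subgroups, then it remains so after a suitable infinite virtually cyclic subgroup is added to the collection.
\end{proposition}

We only need the Malnormal Special Quotient Theorem for finite peripheral quotients.

\begin{theorem}[{\cite{wise}, \cite[Theorem 2.7]{AGM16}}]
\label{MSQT}
Suppose that $G$ is hyperbolic and virtually special. There exist finite-index subgroups $\dot P_i < P_i$ such that $\bar G$ is hyperbolic and virtually special whenever each $N_i$ is a finite-index subgroup of $\dot P_i$.
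\end{theorem}

The \emph{height} of a subgroup $H < G$ is the largest $n$ for which there are distinct cosets $g_1H, \ldots, g_nH$ with $\bigcap g_i H g_i^{-1}$ infinite. It is $0$ if $H$ is finite. It equals the index if $H$ is infinite and of finite index. Quasiconvex subgroups of hyperbolic groups have finite height \cite{GMRS}.

\begin{theorem}[{\cite[Appendix]{agol}, see also \cite{AGM09}}]
\label{height}
Let $H$ be an infinite quasiconvex subgroup of a hyperbolic group $G$. Then $G$ is hyperbolic relative to a collection $\{P_1, \ldots, P_m\}$ admitting finite-index subgroups $P_i' < P_i$, contained in $H$, with the following property. Let $A \subset G \setminus H$ be finite. For all sufficiently long fillings in which each $N_i$ is a finite-index subgroup of $P_i'$:
\begin{itemize}
\item $\bar G$ is hyperbolic, and the image $\bar H$ of $H$ is quasiconvex;
\item the height of $\bar H$ is strictly smaller than that of $H$;
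\item the image of $A$ is disjoint from $\bar H$.
\end{itemize}
\end{theorem}

In the language of the references, the collection is the peripheral structure induced by $H$, and the condition $N_i < P_i'$ ensures that the filling is an $H$-filling.

\subsection{Periodic colourings}

\begin{definition}
A \emph{colouring} of a finitely generated group $G$ is a map $\chi \colon G \to \{0,1\}$. Given $r \geq 1$, join two elements by an edge if they have the same colour and are at distance at most $r$. The components of this graph are the \emph{$r$-clusters} of $\chi$.

If $K$ is a finite-index normal subgroup, then $\chi$ is \emph{$K$-periodic} if it factors through $G/K$. In that case $K$ permutes the $r$-clusters by left multiplication, with finitely many orbits. We write $K_\Omega$ for the stabiliser of a cluster $\Omega$.

We say that $G$ is \emph{colourable along} a sequence $(K_r)_{r \geq 1}$ of finite-index normal subgroups if, for every $r$, it has a $K_r$-periodic colouring whose $r$-clusters are finite.
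\end{definition}

\begin{lemma}
\label{clusters}
Let $\chi$ be a $K$-periodic colouring of $G$, and let $r \geq 1$. For every $r$-cluster $\Omega$, the group $K_\Omega$ is finitely generated. If $M \lhd G$ is contained in $K$ and every $K_\Omega$ has finite image in $G/M$, then the induced colouring of $G/M$ has finite $r$-clusters.
\end{lemma}

\begin{proof}
An element of $K$ that sends some point of $\Omega$ into $\Omega$ belongs to $K_\Omega$. So $K_\Omega$ acts freely, with finitely many orbits, on the connected locally finite graph $\Omega$. Hence it is finitely generated. Monochromatic sequences with steps of length at most $r$ lift from $G/M$ to $G$. Thus every cluster in $G/M$ is the image of a cluster $\Omega$, and so it is a finite union of orbits of the image of $K_\Omega$.
\end{proof}

The next proposition is our criterion. The arguments are of a known type: compare \cite[Chapter 11]{roe} for amenability and \cite{BDGW} for the vanishing of homology.

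\begin{proposition}
\label{criterion}
Let $G$ be an infinite finitely generated group that is colourable along $(K_r)$. Then $\asdim G = 1$ and $G$ is amenable. If the indices $[G : K_r]$ and the orders of all finite subgroups of $G$ are invertible in $k$, then $\hd_k G = 1$.
\end{proposition}

\begin{proof}
Fix $r$, write $K = K_r$, and take a $K$-periodic colouring with finite $r$-clusters. There are finitely many orbits of clusters, so their diameters are uniformly bounded. Distinct clusters of the same colour are at distance greater than $r$. The existence of such a cover for every $r$ is the definition of $\asdim G \leq 1$. Equality holds because $G$ is infinite and finitely generated.

For amenability, take $r = 2n$, and for each cluster $\Omega$ let $u_\Omega(g) \coloneqq \max\{0, n - d(g, \Omega)\}$. At most two clusters lie within distance $n$ of a given point. So for all $g \in G$ and $s \in S$,
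\[
\sum_\Omega u_\Omega(g) \geq n, \qquad \sum_\Omega |u_\Omega(g) - u_\Omega(gs)| \leq 2.
\]
Let $u \coloneqq \sum u_\Omega / |K_\Omega|$, where $\Omega$ ranges over representatives of the $K$-orbits of clusters. This function is finitely supported. Summing the two inequalities over a transversal of $K$ gives
\[
\sum_{g \in G} u(g) \geq n[G:K], \qquad \sum_{g \in G} |u(g) - u(gs)| \leq 2[G:K].
\]
As $n$ is arbitrary, Reiter's condition holds.

Now let $B_j = k[G^{j+1}]$ be the homogeneous bar resolution, and let $B^r_*$ be the subcomplex spanned by tuples of diameter at most $r$. Both consist of free $kG$-modules. For a right $kG$-module $A$, every class in $H_j(G; A)$ is in the image of
\begin{equation}
\label{eq:rips}
H_j(A \otimes_{kG} B_*^r) \to H_j(A \otimes_{kG} B_*)
\end{equation}
for some $r$. We show that this map vanishes for $j \geq 2$.

Let $\mathcal N$ be the graph whose vertices are the $r$-clusters, two of them being adjacent if they are distinct and at distance at most $r$. Adjacent clusters have different colours, so $K$ acts on $\mathcal N$ without inversions. The stabilisers are finite, so the simplicial chain complex $C_*(\mathcal N; k)$ consists of projective $kK$-modules. A set of diameter at most $r$ meets at most one cluster of each colour. Hence sending each element to its cluster defines an augmentation-preserving $K$-chain map $B_*^r \to C_*(\mathcal N; k)$. By projectivity there is also such a map $C_*(\mathcal N; k) \to B_*$. Since $B_*^r$ is free and $B_*$ is a resolution, the composition is $K$-chain homotopic to the inclusion. As $\mathcal N$ is a graph, the analogue of \eqref{eq:rips} for $K$ vanishes for $j \geq 2$.

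The natural map $A \otimes_{kK} B_*^r \to A \otimes_{kG} B_*^r$ has a section as a map of complexes, namely the transfer divided by $[G:K]$. So it is surjective on homology, and \eqref{eq:rips} vanishes too. This proves that $\hd_k G \leq 1$. If $\hd_k G$ were $0$, then the finitely presented $kG$-module $k$ would be flat, hence projective, and $G$ would be finite.
\end{proof}

Both constructions pass to the limit through the following lemma. Its first conclusion is the argument for residual finiteness in \cite[Section 3]{FF}.

\begin{lemma}
\label{limit}
Let $\pi_i \colon G_i \to G_{i+1}$, for $i \geq 1$, be epimorphisms of infinite finitely generated groups, with direct limit $G_\infty$. Let $K_i \lhd G_i$ be finite-index subgroups such that, for every $i$:
\begin{enumerate}
\item $\ker \pi_i < K_i$ and $K_{i+1} < \pi_i(K_i)$;
\item the ball of radius $i$ in $G_i$ embeds in $G_i/K_i$;
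\item $G_i$ has a $K_i$-periodic colouring such that the stabiliser in $K_i$ of each $i$-cluster has finite image in $G_\infty$.
\end{enumerate}
Then the maps $G_i \to G_i/K_i$ factor through $G_\infty$ and separate its points. Moreover, $G_\infty$ is infinite and colourable along the images of the $K_i$.
\end{lemma}

\begin{proof}
By (1) and induction on $j - i$, the kernel of $G_i \to G_j$ lies in $K_i$ for all $j > i$. So $G_i \to G_i/K_i$ factors through $G_\infty$. A non-trivial element of $G_\infty$ of length at most $i$ lifts to the ball of radius $i$ in $G_i$, so it survives in $G_i/K_i$ by (2). Since $G_i$ is infinite, (2) also gives $|G_i/K_i| > i$, so $G_\infty$ is infinite. Colourability follows from (3) and Lemma \ref{clusters}.
\end{proof}

\subsection{Graph products}
\label{s:graph}

This subsection is only needed in Section \ref{s:p}. Fix a prime $p$. For a finite simplicial graph $\Lambda$ with vertex set $V$, and a power $q > 1$ of $p$, let
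\[
W = W(\Lambda, q) \coloneqq \langle a_v, \ v \in V \mid a_v^q = 1, \ [a_u, a_v] = 1 \text{ if $u$ and $v$ are adjacent} \rangle.
\]
For $I \subset V$, the subgroup $W_I \coloneqq \langle a_v : v \in I \rangle$ is the graph product over the full subgraph on $I$, and it is a retract of $W$. Its conjugates are called \emph{parabolic}, and they are \emph{proper} if $I \neq V$. We write $\lk(I)$ for the set of vertices adjacent to every vertex of $I$. We call $\Lambda$ \emph{irreducible} if $|V| \geq 2$ and the complement graph of $\Lambda$ is connected.

Each vertex $v$ gives a splitting
\[
W = W_{V \setminus \{v\}} *_{W_{\lk(v)}} \big( W_{\lk(v)} \times \langle a_v \rangle \big).
\]
Let $T_v$ be its Bass--Serre tree. Let $x_v$ be the vertex corresponding to the first factor, and let $e_v$ be the edge corresponding to $W_{\lk(v)}$. We orient each edge towards its endpoint in the orbit of $x_v$.

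\begin{proposition}
\label{graphfacts}
The following hold.
\begin{enumerate}
\item $W$ is residually a finite $p$-group \cite{green}.
\item A subgroup of $W$ that fixes a point in every $T_v$ is finite.
\item Every intersection of parabolic subgroups is parabolic. If $P$ is parabolic and $wPw^{-1} < P$, then $wPw^{-1} = P$. The normaliser of $W_I$ is $W_{I \cup \lk(I)}$ \cite[Section 3]{AM}.
\end{enumerate}
\end{proposition}

Item (2) follows from the normal form theorem \cite{green}. Indeed, $d(x_v, wx_v)$ is twice the number of syllables from $\langle a_v \rangle$ in a reduced word for $w$. So a subgroup with bounded orbits in every $T_v$ has bounded syllable length.

\begin{lemma}
\label{rays}
Suppose that $\Lambda$ is irreducible and that $h \in W$ is hyperbolic on every $T_v$. Then for every $v$, no non-trivial element of $W$ fixes pointwise a ray in the axis of $h$ in $T_v$.
\end{lemma}

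\begin{proof}
The pointwise stabiliser $P$ of the ray is an intersection of edge stabilisers, so it is conjugate to some $W_I$ with $I \neq V$. One of $h^{\pm 1}$ maps the ray into itself, so $h$ normalises $P$ by Proposition \ref{graphfacts}(3). A proper parabolic subgroup fixes a vertex in one of the trees, so it does not contain $h$. Hence $I \cup \lk(I) = V$, and irreducibility forces $I = \emptyset$.
\end{proof}

Let $\bar A$ be a finite $p$-quotient of $W_{V \setminus \{v\}}$, and let $\bar C$ be the image of $W_{\lk(v)}$ in it. We call the induced epimorphism
\[
\rho \colon W \to D \coloneqq \bar A *_{\bar C} \big( \bar C \times \langle a_v \rangle \big)
\]
a \emph{$v$-quotient}. It comes with an equivariant, orientation-preserving map from $T_v$ to the Bass--Serre tree $T_D$ of $D$. The map $D \to \bar A \times \langle a_v \rangle$ is injective on both factors, so its kernel is a finitely generated free normal subgroup of $p$-power index. In particular, $D$ is residually a finite $p$-group.

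\begin{lemma}
\label{vquotient}
If $h \in W$ is hyperbolic on $T_v$, then there is a $v$-quotient such that $\rho(h)$ is hyperbolic on $T_D$. If $h$ and $h'$ are hyperbolic with distinct axes, then there is a $v$-quotient such that $\rho(h)$ and $\rho(h')$ are hyperbolic with distinct axes.
\end{lemma}

\begin{proof}
Being a retract, $W_{\lk(v)}$ is closed in the pro-$p$ topology of $W_{V \setminus \{v\}}$. So we can choose $\bar A$ in such a way that finitely many given pairs of distinct edges at $x_v$ have distinct images. At vertices outside the orbit of $x_v$, the map $T_v \to T_D$ is always locally injective. Hence it can be made injective on any given finite subtree.

If this subtree contains a segment $[x, h^2x]$ of the axis of $h$, then the whole axis is mapped locally injectively, hence injectively. Its image is then an axis for $\rho(h)$. For the second statement, do the same for $h'$, and pick a vertex $y$ on the axis of $h'$ but not on that of $h$. Include in the subtree the geodesic from $y$ to the axis of $h$, together with the two edges of this axis at its endpoint. Then the image of $y$ is not on the axis of $\rho(h)$.
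\end{proof}

\section{A first construction}
\label{s:first}

In this section we prove a version of the main theorem with rational coefficients and no control on the primes. The inductive step has two parts. The first makes a given subgroup finite.

\begin{lemma}
\label{makefinite}
Let $G$ be a non-elementary hyperbolic virtually special group. Let $K \lhd G$ have finite index, and let $H < G$ be quasiconvex of infinite index. Then there exists $M \lhd G$ such that
\begin{itemize}
\item $M < K$;
\item $G/M$ is non-elementary hyperbolic and virtually special;
\item the image of $H$ in $G/M$ is finite.
\end{itemize}
\end{lemma}

\begin{proof}
We argue by induction on the height $n$ of $H$. If $n = 0$, take $M = \{1\}$. Otherwise, let $P_1, \ldots, P_m$ be given by Theorem \ref{height}. Each $P_i$ is virtually contained in $H$, so it is a proper subgroup. Applying Proposition \ref{elementary} twice, we find infinite virtually cyclic subgroups $E_1, E_2$ such that $G$ is hyperbolic relative to $\{P_1, \ldots, P_m, E_1, E_2\}$. Choose distinct cosets $g_0H, \ldots, g_nH$, and let $A \coloneqq \{g_i^{-1}g_j : i \neq j\}$.

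By residual finiteness, there are arbitrarily long fillings in which each $N_i \lhd P_i$ has finite index in $K \cap \dot P_i \cap P_i'$. Choose one that is long enough for Theorem \ref{height}, and also for Theorem \ref{filling} applied to the larger collection, with trivial kernels in $E_1$ and $E_2$. Its kernel lies in $K$, and $\bar G$ is hyperbolic and virtually special by Theorem \ref{MSQT}. The images of $E_1$ and $E_2$ are infinite and have finite intersection, so $\bar G$ is non-elementary.

The subgroup $\bar H$ is quasiconvex. Its height is less than $n$ and its index is greater than $n$, so its index is infinite. We conclude by applying the inductive hypothesis to $\bar G$, $\bar H$ and the image of $K$.
\end{proof}

The second part produces the colourings.

\begin{lemma}
\label{slabs}
Let $G$ be a non-elementary hyperbolic virtually special group, and let $r \geq 1$. Then there exist a finite-index subgroup $K \lhd G$, a $K$-periodic colouring, and a quasiconvex subgroup $H < G$ of infinite index, such that $K_\Omega$ is conjugate into $H$ for every $r$-cluster $\Omega$.
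\end{lemma}

\begin{proof}
Let $L = \pi_1(X)$ be a finite-index subgroup of $G$, with $X$ compact special. We first arrange that $X$ has a non-separating hyperplane. Each hyperplane of $X$ gives an action of $L$ on a dual tree, and the combinatorial distance in the universal cover is the sum of the distances in these trees. As $L$ is infinite, one of the actions has no fixed point. If the corresponding hyperplane separates, then $L = A *_C B$, with $C$ quasiconvex and proper in both factors. By separability, $L$ has a finite quotient in which the image of $C$ is proper in the images of $A$ and $B$. The quotient of the tree by the kernel is a finite graph with all valences at least $2$, so it has a non-separating edge. We replace $X$ by the corresponding finite cover.

Let $\varphi \colon L \to \Z$ be the intersection number with a non-separating hyperplane. In the associated infinite cyclic cover of $X$, remove the open carriers of two lifts of this hyperplane. The part between them is a compact locally convex subcomplex, and these subcomplexes exhaust the cover. Hence every finitely generated subgroup of $\ker \varphi$ lies in a subgroup of $\ker \varphi$ that is quasiconvex in $G$.

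Choose a right transversal $T$ of $L$ in $G$, and define $f \colon G \to \Z$ by $f(lt) \coloneqq \varphi(l)$ for $l \in L$ and $t \in T$. Then $f(lg) = \varphi(l) + f(g)$. Since $T$ is finite, there is $n \geq 1$ such that $|f(g) - f(g')| \leq n$ whenever $d(g, g') \leq r$. Set
\[
\chi(g) \coloneqq \lfloor f(g)/n \rfloor \bmod 2.
\]
This colouring is $K$-periodic, where $K$ is the normal core of $\varphi^{-1}(2n\Z)$ in $G$. By the choice of $n$, the function $\lfloor f/n \rfloor$ is constant on each $r$-cluster $\Omega$. So $f$ is bounded on $\Omega$, which forces $K_\Omega < \ker \varphi$.

By Lemma \ref{clusters}, the stabilisers of representatives of the finitely many $K$-orbits of clusters generate a finitely generated subgroup of $\ker \varphi$. Let $H < \ker \varphi$ be a quasiconvex subgroup containing it.
\end{proof}

\begin{theorem}
\label{rational}
Every non-elementary hyperbolic virtually special group has an infinite residually finite torsion quotient $G_\infty$ that is amenable and satisfies $\asdim G_\infty = \hd_\Q G_\infty = 1$.
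\end{theorem}

\begin{proof}
Call the group $G_1$, and enumerate its elements as $g_1, g_2, \ldots$. Suppose that we have constructed a non-elementary hyperbolic virtually special quotient $G_i$. Apply Lemma \ref{slabs} to $G_i$ with $r = i$, obtaining $K$, a colouring, and $H$. By residual finiteness, there is a finite-index subgroup $K_i \lhd G_i$, contained in $K$, such that the ball of radius $i$ embeds in $G_i/K_i$. If $i > 1$, we also require that $K_i < \pi_{i-1}(K_{i-1})$.

Now apply Lemma \ref{makefinite} twice: first to $H$, and then to the cyclic subgroup generated by the image of $g_i$. This gives an epimorphism $\pi_i \colon G_i \to G_{i+1}$ onto a non-elementary hyperbolic virtually special group, with kernel in $K_i$, such that $H$ and $\langle g_i \rangle$ have finite image in $G_{i+1}$.

The direct limit $G_\infty$ is a torsion group. By Lemma \ref{limit} it is infinite, residually finite and colourable, and Proposition \ref{criterion} gives the remaining properties.
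\end{proof}

\section{Controlling the torsion}
\label{s:p}

We now fix a prime $p$ and repeat the construction, using only finite $p$-quotients.

\begin{theorem}
\label{pgroup}
There exists an infinite, $2$-generated, residually finite $p$-group that is colourable along a sequence of normal subgroups of $p$-power index.
\end{theorem}

\subsection{Filtered colimits}

We first deduce the results stated in the introduction.

\begin{proof}[Proof of the Main Theorem]
Let $G$ be given by Theorem \ref{pgroup}, and suppose that $p$ is invertible in $k$. By Proposition \ref{criterion}, $G$ is amenable and $\asdim G = \hd_k G = 1$. Elementary amenable torsion groups are locally finite \cite{chou}, so $G$ is not elementary amenable.

For a suitable $n \geq 1$, the group $G$ is a quotient of
\[
J \coloneqq \langle x, y \mid x^n, y^n, (xy)^n \rangle.
\]
Every action of $J$ on a tree has a fixed point \cite[I.6.5]{serre}. By Dunwoody's theorem, every homomorphism from $J$ to a group with $\cd_k \leq 1$ therefore has finite image. If $G$ were a filtered colimit of such groups, then the epimorphism $J \to G$ would factor through one of them, because $J$ is finitely presented. This is impossible, as $G$ is infinite.

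In particular $\cd_k G \geq 2$. The reverse inequality holds because $\cd_k \leq \hd_k + 1$ for countable groups \cite[Theorem 4.6]{bieri}.
\end{proof}

\begin{corollary}
\label{higher}
Suppose that some prime is invertible in $k$. For every $\ell \geq 1$ there is a finitely generated group with $\hd_k = \ell$ that is not a filtered colimit of groups with $\cd_k \leq \ell$.
\end{corollary}

\begin{proof}
Let $G$ and $J$ be as above. Taking a direct product with $\Z$ increases both $\hd_k$ and $\cd_k$ by one, so $\hd_k(G \times \Z^{\ell-1}) = \ell$. If this group were such a colimit, then the map $J \times \Z^{\ell-1} \to G \times \Z^{\ell-1}$ would factor through a group with $\cd_k \leq \ell$. The kernel of this map lies in $J$. So the image in the intermediate group has the form $\bar J \times \Z^{\ell-1}$, where $\bar J$ is a quotient of $J$ that surjects onto $G$. Then $\cd_k \bar J \leq 1$, so $\bar J$ is finite, a contradiction.
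\end{proof}

\subsection{Admissible groups}

We use the notation of Section \ref{s:graph}. A finite $p$-group $Q$ acting on $\Lambda$ acts on $W = W(\Lambda, q)$ by permuting the generators. The group $\Gamma \coloneqq W \rtimes Q$ then acts on the oriented forest $\bigsqcup_v T_v$, with $tx_v = x_{tv}$ and $te_v = e_{tv}$ for $t \in Q$. The following class takes the place of non-elementary hyperbolic virtually special groups.

\begin{definition}
A finitely generated subgroup $G < W \rtimes Q$ is \emph{admissible} if $\Lambda$ is irreducible, the image of $G$ in $Q$ is transitive on $V$, and $G$ is not virtually cyclic.
\end{definition}

We write $G_W \coloneqq G \cap W$.

\begin{lemma}
\label{structure}
Let $G < W \rtimes Q$ be transitive on $V$.
\begin{enumerate}
\item If a finite-index subgroup of $G_W$ fixes a point in some $T_v$, then $G$ is finite.
\item If $G$ is admissible, then some $h \in G_W$ is hyperbolic on every $T_v$.
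\item If $G$ is admissible, then for every $v$ there is a $v$-quotient $\rho$ such that $\rho(G_W)$ is not virtually abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The group $G_W$ has a finite orbit in $T_v$, so it fixes a point. As $G$ normalises $G_W$ and permutes the trees transitively, $G_W$ fixes a point in each of them. Now apply Proposition \ref{graphfacts}(2).

(2) By (1), the finitely generated group $G_W$ has no fixed point in $T_v$, so it contains a hyperbolic element \cite[I.6.5]{serre}. Lemma \ref{vquotient} gives a $v$-quotient $\rho_v$ such that $\rho_v(G_W)$ is infinite. Let $L < G_W$ be a finite-index subgroup such that every $\rho_v(L)$ is free. A group is not a finite union of subgroups of infinite index \cite{neumann}, so some $h \in L$ lies outside every $\ker \rho_v$. Each $\rho_v(h)$ has infinite order, whereas vertex stabilisers of $T_v$ have finite image under $\rho_v$. So $h$ is hyperbolic on every $T_v$.

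(3) By Lemma \ref{rays}, the stabiliser in $W$ of the axis of $h$ in $T_v$ acts faithfully on this axis, so it is virtually cyclic. It therefore does not contain $G_W$, and some $G_W$-conjugate $h'$ of $h$ has a different axis. Apply Lemma \ref{vquotient} to $h$ and $h'$. Hyperbolic elements with distinct axes have no commuting non-zero powers, so $\rho(G_W)$ is not virtually abelian.
\end{proof}

Fix an admissible group $G < \Gamma = W \rtimes Q$ and an element $h$ as in (2). Let $\mathcal K$ be the set of normal subgroups of $\Gamma$ of $p$-power index that are contained in $W$. Every normal subgroup of $W$ of $p$-power index contains a member of $\mathcal K$, namely the intersection of its $Q$-conjugates. In particular $\bigcap \mathcal K = \{1\}$. We say that a statement holds \emph{for deep $K$} if it holds for all $K \in \mathcal K$ contained in some fixed member of $\mathcal K$. Finitely many such statements hold simultaneously for deep $K$.

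Let $E$ be the set of edges of $\bigsqcup_v T_v$. For $K \in \mathcal K$, the group $\Gamma/K$ acts on the finite set $K \backslash E$. We write $\bar e$ for the class of an edge $e$. The next three lemmas describe this action for deep $K$.

\begin{lemma}
\label{orbits}
Let $e \in E$, $g \in G$ and $n \geq 1$. For deep $K$, the group $\langle g \rangle$ has more than $n$ orbits on $G\bar e$.
\end{lemma}

\begin{proof}
Each $\langle g \rangle$-orbit is a union of at most $|Q|$ orbits of $\langle g^{|Q|} \rangle$, so we may assume that $g \in G_W$. Suppose that $e$ lies in $T_v$, and take $\rho \colon W \to D$ as in Lemma \ref{structure}(3). The image $B < D$ of the stabiliser of $e$ in $W$ is finite.

Let $\theta$ be a map from $D$ onto a finite $p$-group, and let $i(\theta)$ be the index of $\langle \theta\rho(g) \rangle$ in $\theta\rho(G_W)$. If $K < \ker \theta\rho$, then $G_W \bar e$ maps equivariantly onto the $G_W$-orbit of the trivial coset in $\theta(D)/\theta(B)$. That orbit has at least $|\theta\rho(G_W)|/|B|$ points, so $\langle g \rangle$ has at least $i(\theta)/|B|$ orbits on it.

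It remains to see that $i(\theta)$ is unbounded. Otherwise, choose $\theta_0$ that maximises it. Whenever $\ker \theta < \ker \theta_0$ we have $i(\theta) = i(\theta_0)$, so $\theta$ maps $\rho(G_W) \cap \ker \theta_0$ into $\langle \theta\rho(g) \rangle$. As $D$ is residually a finite $p$-group, $\rho(G_W) \cap \ker \theta_0$ is abelian. This contradicts the choice of $\rho$.
\end{proof}

For an edge $e = we_v$, let $Z_e \coloneqq w \langle a_v \rangle w^{-1}$. This is well defined because $W_{\lk(v)}$ centralises $a_v$, and $Z_{\gamma e} = \gamma Z_e \gamma^{-1}$ for all $\gamma \in \Gamma$. We define a graph $\Delta_K$ with vertex set $K \backslash E$ as follows. Distinct vertices $\bar e$ and $\bar e'$ are adjacent if there is a proper parabolic subgroup of $W$ whose image in $W/K$ contains the images of both $Z_e$ and $Z_{e'}$. The group $\Gamma/K$ acts on $\Delta_K$.

\begin{lemma}
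\label{far}
Let $e, e' \in E$. For every sufficiently large $n$, the following holds for deep $K$: the vertices $h^n \bar e$ and $\bar e'$ of $\Delta_K$ are distinct and non-adjacent.
\end{lemma}

\begin{proof}
In each $T_v$, the fixed sets of the finite groups $Z_e$ and $Z_{e'}$ are non-empty subtrees. By Lemma \ref{rays} they contain no ray in the axis of $h$, so their projections to this axis are bounded. Hence, for large $n$, the fixed sets of $Z_{h^n e}$ and $Z_{e'}$ are disjoint in every $T_v$. The product $y$ of a generator of $Z_{h^n e}$ and a generator of $Z_{e'}$ is then hyperbolic on every $T_v$ \cite[I.6.5]{serre}.

For each $v$, choose a $v$-quotient $\rho \colon W \to D$ such that $\rho(y)$ has infinite order. In some finite $p$-quotient of $D$, the order of the image of $y$ exceeds $|\rho(W_{V \setminus \{v\}})|$. So for deep $K$, the image of $y$ in $W/K$ is not conjugate into the image of any $W_{V \setminus \{v\}}$. Thus the two vertices are not adjacent. They are distinct because $Z_{e'}$ is itself a proper parabolic subgroup.
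\end{proof}

Let $\xi \coloneqq \sum_v x_v$, viewed as a $0$-chain in the forest. For $\gamma \in \Gamma$, let $\sigma(\gamma) \in \Z[E]$ be the unique $1$-chain with boundary $\gamma\xi - \xi$. Then
\begin{equation}
\label{eq:sigma}
\sigma(\gamma\gamma') = \sigma(\gamma) + \gamma\sigma(\gamma'), \qquad \sigma(a_v) = a_ve_v - e_v, \qquad \sigma(t) = 0 \text{ for } t \in Q.
\end{equation}

\begin{lemma}
\label{cycle}
The following holds for deep $K$, with $m = |\Gamma/K|$. The image of $\sigma(h^m)$ in $\Z[K \backslash E]$ is $h$-invariant, and its coefficient at $\bar e$ is non-zero for some edge $e$ in the support of $\sigma(h)$.
\end{lemma}

\begin{proof}
We have $\sigma(h^m) = \sum_{i=0}^{m-1} h^i \sigma(h)$, and $h^m$ acts trivially on $K \backslash E$. So the image of $\sigma(h^m)$ is $h$-invariant, and it is supported on $\langle h \rangle$-translates of the image of the support of $\sigma(h)$. It suffices to show that it is non-zero.

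Choose a vertex $v$ and a $v$-quotient $\rho \colon W \to D$ such that $\rho(h)$ has infinite order. Let $F_0 \lhd D$ be free of $p$-power index, and choose $j \geq 1$ with $\rho(h)^j \in F_0$. The series $F_{i+1} \coloneqq F_i^p[F_i, F_i]$ has trivial intersection, so it has a term $F$ with $\rho(h)^j \in F \setminus [F, F]$. Since $F$ acts freely on $T_D$, the path from $x_v$ to $h^jx_v$ projects to a non-zero $1$-cycle $z$ in the graph $F \backslash T_D$.

For deep $K$ we have $\rho(K) < F$, and hence a map $K \backslash T_v \to F \backslash T_D$. It sends the $T_v$-component of the image of $\sigma(h^{mj})$ to $mz \neq 0$. In $\Z[K \backslash E]$, the image of $\sigma(h^{mj})$ is $j$ times that of $\sigma(h^m)$. So the latter is non-zero.
\end{proof}

\subsection{The inductive step}

The next proposition replaces both Lemma \ref{makefinite} and Lemma \ref{slabs}. Each application makes the current proper parabolic subgroups finite, and moves the next subgroups that we want to make finite into new proper parabolic subgroups.

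\begin{proposition}
\label{step}
Let $G < W \rtimes Q$ be admissible, let $g \in G$, and let $r \geq 1$. Then there exist an admissible group $G' < W' \rtimes Q'$ and an epimorphism $\pi \colon G \to G'$ such that, with $N \coloneqq \pi^{-1}(G' \cap W')$:
\begin{enumerate}
\item $N < G \cap W$, and the ball of radius $r$ in $G$ embeds in $G/N$;
\item $\pi(G \cap P)$ is finite for every proper parabolic subgroup $P < W$;
\item some positive power of $\pi(g)$ lies in a proper parabolic subgroup of $W'$;
\item $G$ has an $N$-periodic colouring such that, for every $r$-cluster $\Omega$, the group $\pi(N_\Omega)$ lies in a proper parabolic subgroup of $W'$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A homomorphism defined on $\Gamma$.} Let $K \in \mathcal K$ and let $q' > 1$ be a power of $p$; both will be chosen below. Write $b_{\bar e}$ for the generators of $W(\Delta_K, q')$, and $\bar\gamma$ for the image of $\gamma$ in $\Gamma/K$. We claim that the formulas
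\[
\Theta(a_v) \coloneqq b_{\bar e_v}^{-1} \, \bar a_v \, b_{\bar e_v} \quad (v \in V), \qquad \Theta(t) \coloneqq \bar t \quad (t \in Q)
\]
define a homomorphism $\Theta \colon \Gamma \to W(\Delta_K, q') \rtimes \Gamma/K$. The relations $a_v^q = 1$ and $ta_vt^{-1} = a_{tv}$, and those of $Q$, are clearly respected. Suppose that $u$ and $v$ are adjacent in $\Lambda$. By irreducibility $\{u, v\} \neq V$, so $\bar e_u$ and $\bar e_v$ are adjacent in $\Delta_K$. Moreover, $a_u$ fixes $e_v$ and $a_v$ fixes $e_u$. Hence $\langle \bar a_u, b_{\bar e_u} \rangle$ commutes with $\langle \bar a_v, b_{\bar e_v} \rangle$, which proves the claim.

Write $\Theta(\gamma) = c(\gamma)\bar\gamma$ with $c(\gamma) \in W(\Delta_K, q')$. Then
\begin{equation}
\label{eq:cocycle}
c(\gamma\gamma') = c(\gamma) \, \big(\gamma \cdot c(\gamma')\big), \qquad c(a_v) = b_{\bar e_v}^{-1} b_{a_v\bar e_v}, \qquad c(t) = 1 \text{ for } t \in Q.
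\end{equation}
This has two consequences. First, for each $\gamma$ there is a finite set $E_\gamma \subset E$, independent of $K$ and $q'$, such that $c(\gamma)$ is a word in the letters $b_{\bar e}$ with $e \in E_\gamma$. Second, by comparison with \eqref{eq:sigma}, the image of $c(\gamma)$ in the abelianisation $(\Z/q')[K \backslash E]$ is the reduction of $\sigma(\gamma)$.

Let $I \subsetneq V$. The images of the edges $we_u$, with $w \in W_I$ and $u \in I$, form a $W_I$-invariant clique in $\Delta_K$. The corresponding generators span a finite subgroup, which contains $c(W_I)$ by \eqref{eq:cocycle}. So $\Theta(W_I)$ is finite, and hence so is $\Theta(P)$ for every proper parabolic subgroup $P$.

\medskip

\emph{The choice of parameters.} Let $R$ be the union of the sets $E_\gamma$, where $\gamma$ ranges over the ball of radius $r$ in $G$. By Lemmas \ref{far} and \ref{orbits}, we can choose first $n$ and then $K$ so that, for every $e$ in the support of $\sigma(h)$:
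\begin{itemize}
\item[(a)] $h^n\bar e$ is distinct from and non-adjacent to $s\bar e$, for every $s \in S \cup \{1\}$;
\item[(b)] for $\gamma \in \{g, h\}$, the group $\langle \gamma \rangle$ has more than $|E_\gamma|$ orbits on $G\bar e$;
\item[(c)] $|G\bar e| \geq p^{|R|^2}$.
\end{itemize}
We also take $K$ deep enough for Lemma \ref{cycle} to apply, and for the ball of radius $r$ in $G$ to embed in $\Gamma/K$. Let $m = |\Gamma/K|$ and $e$ be as in that lemma, and let $\lambda \neq 0$ be the coefficient at $\bar e$. Choose $q' > |\lambda|$.

Let $\Lambda'$ be the full subgraph of $\Delta_K$ on $V' \coloneqq G\bar e$. Set $W' \coloneqq W(\Lambda', q')$ and $Q' \coloneqq GK/K$. The retraction $W(\Delta_K, q') \to W'$ is $Q'$-equivariant. Composing it with $\Theta$ gives a homomorphism
\[
\pi \colon G \to W' \rtimes Q', \qquad \pi(\gamma) = c'(\gamma)\bar\gamma,
\]
where $c'(\gamma)$ is obtained from $c(\gamma)$ by deleting the letters outside $V'$. Let $G' \coloneqq \pi(G)$. Then $N = G \cap K$, so (1) holds. Item (2) holds because $\Theta(P)$ is finite.

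For $\gamma \in \{g, h\}$ we have $\gamma^m \in K$, so $\pi(\gamma^m) = \prod_{i=0}^{m-1} \gamma^i \cdot c'(\gamma)$. The letters in this product lie in at most $|E_\gamma|$ orbits of $\langle \gamma \rangle$. By (b) some letter is missing, so $\pi(\gamma^m)$ lies in a proper parabolic subgroup of $W'$. For $\gamma = g$, this is (3).

\medskip

\emph{The group $G'$ is admissible.} It is transitive on $V'$ by definition. By (a) we have $|V'| \geq 2$, and for every $s \in S$ the vertices $\bar e$ and $s\bar e$ have the common neighbour $h^n\bar e$ in the complement graph of $\Lambda'$. Since $S$ generates $G$, the complement graph is connected. So $\Lambda'$ is irreducible.

Again by (a), $W'$ retracts onto the free product $\langle b_{\bar e} \rangle * \langle b_{h^n\bar e} \rangle$. The image of $\pi(h^m)$ in the abelianisation of this free product is $(\lambda, \lambda)$, and both coordinates are non-zero modulo $q'$. So its image in the free product is not conjugate into a factor, and $\pi(h^m)$ has infinite order. If $G'$ were virtually cyclic, then $\langle \pi(h^m) \rangle$ would have finite index in $G' \cap W'$. But this subgroup lies in a proper parabolic subgroup, so $G'$ would be finite by Lemma \ref{structure}(1), a contradiction.

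\medskip

\emph{The colouring.} Write $|V'| = p^j$. There is a chain of $j + 1$ subgroups from the stabiliser of $\bar e$ in $Q'$ up to $Q'$, each of index $p$ in the next. Their orbits through $\bar e$ are strictly increasing and invariant under the stabiliser. So $Q'$ has at least $j + 1$ orbits on $V' \times V'$. By (c) we have $j + 1 > |R|^2$. Hence some pair $(y_0, y_1) \in V' \times V'$ has an orbit that misses $\bar R \times \bar R$, where $\bar R$ is the image of $R$ in $K \backslash E$. In other words, no translate $\gamma\bar R$ with $\gamma \in G$ contains both $y_0$ and $y_1$.

Set $\chi(\gamma) \coloneqq 0$ if $y_0 \notin \gamma\bar R$, and $\chi(\gamma) \coloneqq 1$ otherwise. This colouring is $N$-periodic, and $y_{\chi(\gamma)} \notin \gamma\bar R$ for every $\gamma \in G$.

Let $\Omega$ be an $r$-cluster of colour $\varepsilon$, and fix $\gamma_0 \in \Omega$. Given $\nu \in N_\Omega$, choose a sequence $\gamma_0, \gamma_1, \ldots, \gamma_l = \nu\gamma_0$ in $\Omega$ with steps of length at most $r$. Since $\nu$ acts trivially on $W'$, the cocycle identity gives
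\[
\pi(\nu) \, c'(\gamma_0) = c'(\gamma_l) = c'(\gamma_0) \prod_{i=0}^{l-1} \gamma_i \cdot c'(\gamma_i^{-1}\gamma_{i+1}).
\]
The letters of the $i$-th factor are indexed by elements of $\gamma_i\bar R$, and this set does not contain $y_\varepsilon$. Therefore
\[
\pi(N_\Omega) < c'(\gamma_0) \, W'_{V' \setminus \{y_\varepsilon\}} \, c'(\gamma_0)^{-1},
\]
which proves (4).
\end{proof}

\subsection{Proof of Theorem \ref{pgroup}}

Let $\Lambda_1$ consist of $p^2$ isolated vertices, permuted cyclically by $Q_1 = \Z/p^2$, and let $W_1 = W(\Lambda_1, p)$. The group
\[
G_1 \coloneqq W_1 \rtimes Q_1 \cong \Z/p * \Z/p^2
\]
is $2$-generated and admissible. Enumerate its elements as $g_1, g_2, \ldots$.

Given an admissible quotient $G_i < W_i \rtimes Q_i$ of $G_1$, apply Proposition \ref{step} with $r = i$ and with $g$ the image of $g_i$. This gives an epimorphism $\pi_i$ onto an admissible group $G_{i+1} < W_{i+1} \rtimes Q_{i+1}$. Let $K_i \lhd G_i$ be the subgroup $N$ from the proposition, which has $p$-power index.

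We check the hypotheses of Lemma \ref{limit}. By the definition of $K_i$ and Proposition \ref{step}(1), we have
\[
\ker \pi_i < K_i, \qquad K_{i+1} < G_{i+1} \cap W_{i+1} = \pi_i(K_i),
\]
and the ball of radius $i$ embeds in $G_i/K_i$. Item (4) of the proposition at step $i$, followed by item (2) at step $i+1$, gives a $K_i$-periodic colouring of $G_i$ such that the stabiliser of each $i$-cluster has finite image in $G_{i+2}$. So the direct limit $G_\infty$ is infinite, residually a finite $p$-group, and colourable along the images of the $K_i$.

In the same way, items (3) and (2) show that the image of $g_i$ in $G_{i+2}$ has finite order. Hence $G_\infty$ is a torsion group. Being residually a finite $p$-group, it is a $p$-group. \qed

\section{Concluding remarks}
\label{s:remarks}

Let $G$ be the $p$-group constructed above, and suppose that $p$ is invertible in $k$.

\medskip

On subgroups and quotients:

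\begin{remark}
Every subgroup $L < G$ is $k$-acyclic, since $\hd_k L \leq 1$ and $L^{\mathrm{ab}} \otimes k = 0$. Moreover, every quotient $G/L$ has $\hd_k \leq 1$. Indeed, for a $k[G/L]$-module $A$ we have $H_1(L; A) = L^{\mathrm{ab}} \otimes A = 0$. By the five-term exact sequence, $H_2(G/L; A)$ is a quotient of $H_2(G; A) = 0$. Every infinite finitely generated group has a just-infinite quotient, so the conjecture of Bridson and Kropholler also fails among just-infinite groups.
\end{remark}

On box spaces:

\begin{remark}
Write $K_j$ also for its image in $G$. The colouring at scale $r$ descends to $G/K_j$ for every $j \geq r$, and the diameters of its clusters do not increase. So the box space $\bigsqcup_j G/K_j$, a sequence of Cayley graphs of finite $p$-groups, has asymptotic dimension one.
\end{remark}

On integral coefficients:

\begin{remark}
\label{rem:integral}
Torsion is essential to our method, since the stabilisers of the clusters are made finite and cannot be expected to become trivial. We therefore do not decide whether groups with $\hd_\Z = 1$ are locally free \cite[Conjecture II.11]{BK}. A counterexample would violate the Atiyah conjecture \cite{KLL}. For the same reason, we do not answer the integral form of Degrijse's question, which asks whether amenable groups with $\cd_\Z < \infty$ are virtually solvable \cite{degrijse}.
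\end{remark}

\end{document}
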